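\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}

\title[Partial regularity of viscosity solutions]{Partial regularity for viscosity solutions of the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that continuous viscosity solutions of the special Lagrangian equation in dimension $n\ge3$ are analytic on an open dense set whenever the phase satisfies $|\Theta|>(n-4)\pi/2$. No convexity or differentiability is assumed. In every dimension this range extends a full $\pi$ below the critical phase, into a regime where the equation is not concave and singular solutions exist. As a consequence, a gradient bound alone yields a Hessian bound on some ball of controlled radius.
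\end{abstract}

\maketitle

\section{Introduction}

We study continuous viscosity solutions, on domains in $\re^n$, of the special Lagrangian equation
\begin{equation}\label{eq}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta,
\end{equation}
with constant phase $\Theta\in(-n\pi/2,n\pi/2)$. Harvey and Lawson showed that smooth solutions have area-minimizing gradient graphs \cite{HL1}. They later showed that, for every phase, the Dirichlet problem on a uniformly convex domain has a unique continuous viscosity solution \cite{HL2}.

\smallskip
When $|\Theta|\ge(n-2)\pi/2$, the level set of $F$ is convex \cite{Y} and viscosity solutions are analytic \cite{WaY,WY2}. Below this critical value they can be singular. There are $C^{1,\alpha}$ examples due to Nadirashvili--Vl\u{a}du\c{t} \cite{NV} and Wang--Yuan \cite{WY1}, and a $C^{1,1}$ example in dimension five due to Bhattacharya--Orriols--Skorobogatova \cite{BOS}. Mooney--Savin \cite{MS} found solutions whose gradient jumps across a hypersurface, and Mooney--Shankar \cite{MSh} extended these to every subcritical phase. The interior gradient estimate also fails \cite{FLW}.

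\smallskip
In the positive direction, convex solutions are analytic by Chen--Shankar--Yuan \cite{CSY}. Mooney--Shankar \cite{MSh} determined exactly how far convexity can be relaxed, and Fan \cite{F} studied the gradient graphs of semi-convex solutions with Sobolev regularity. Any semi-convex solution is analytic almost everywhere, by Alexandrov's theorem and Savin's small perturbation theorem \cite{S}; see \cite{Sh,F}. The same reasoning applies under the integral bounds of \cite{Fu}. But the solution of a Dirichlet problem is not known to satisfy any of these hypotheses.

\smallskip
The question we address is whether a general viscosity solution with subcritical phase must be smooth anywhere at all.

\begin{thm}[Partial regularity]\label{thm:reg}
Let $n\ge3$ and $|\Theta|>(n-4)\pi/2$. Every continuous viscosity solution of \eqref{eq} in an open set $\Omega\subset\re^n$ is real analytic on an open dense subset of $\Omega$.
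\end{thm}

This covers all phases when $n=3$, all nonzero phases when $n=4$, and the two outermost subcritical intervals of length $\pi$ when $n\ge5$. By \cite{MSh}, the singular set can contain a piece of hypersurface at each of these subcritical phases. Although interior Hessian estimates are false there, Theorem \ref{thm:reg} provides a substitute.

\begin{thm}[Uniform estimate]\label{thm:est}
Let $n$ and $\Theta$ be as above, and let $L>0$. There are $r_0,C_0>0$, depending only on $n,\Theta,L$, with the following property. If $u$ is a viscosity solution of \eqref{eq} in $B_1$ with $|Du|\le L$, then $u$ is analytic with $|D^2u|\le C_0$ in some ball of radius $r_0$.

Consequently, at almost every singular point $z$ of any continuous viscosity solution,
\begin{equation}\label{osc}
\lim_{r\to0}\ r^{-1}\inf_{p\in\re^n}\|Du-p\|_{L^\infty(B_r(z))}=\infty.
\end{equation}
\end{thm}

These results leave two questions open. We do not prove that the singular set has measure zero, and our method does not reach the phases $|\Theta|\le(n-4)\pi/2$. Also, the constants in Theorem \ref{thm:est} come from compactness and are not effective.

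\smallskip
By Savin's theorem, it is enough to find one point of twice differentiability in each ball. The difficulty is that the ellipticity of $F$ at a Hessian of size $1/\rho$ is $\rho^2$. Comparing $u$ with a translate of size $\rho$ produces a test function from below whose Hessian has size $1/\rho$ and whose phase is $\Theta-O(\rho)$. Sending one eigenvalue from $1/\rho$ to $+\infty$ raises the phase by only about $\rho$. So this argument misses bounding the Hessian of $u$ by a constant factor. Our proof gains an arbitrarily large factor, in three stages.

\smallskip
First, we maximize a quantity of the form $f+|Df|^2/4a$, where $f$ is $u$ minus a paraboloid. This gives either a point of twice differentiability, or a convex Hamilton--Jacobi inequality that is saturated at a point. In the second case there are short segments along which $u$ bends downward at the large rate $a$. The use of nearly calibrated segments is borrowed from weak KAM theory \cite{Fa}.

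\smallskip
Second, near these segments we take a sup-convolution in the direction of the segment only. This is a viscosity version of the partial rotation of Wang--Yuan \cite{WY1}. It raises the phase by almost $\pi$, and so it yields a subsolution with supercritical phase. Such subsolutions can be averaged.

\smallskip
The third stage is the main new ingredient. We average the subsolution over $N$ transversal scales, against a kernel with radial density $h/s^2$, and slide the average under $u$. If the resulting test function did not bound the Hessian of $u$, then strict concavity of the supercritical equation would force the slope of the subsolution to vary by at least $cN^2h/\rho$. The Hamilton--Jacobi inequality, combined again with strict concavity, allows only $CNh/\rho$.

\smallskip
We use the two-point method of Ishii--Lions \cite{IL} several times. Li and Wei \cite{LW} applied it to \eqref{eq} in dimension three to obtain a sharp Lipschitz estimate for small height, and the choice of variations in Lemma \ref{lem:two} also appears in their argument. Lemma \ref{lem:conc} sharpens the concavity of $-e^{-\gamma F}$ found by Collins--Picard--Wu \cite{CPW}.

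\smallskip
Section \ref{Prelim} collects the linear algebra and a Lipschitz lemma. Section \ref{Crit} gives two criteria for twice differentiability. We prove Theorem \ref{thm:reg} in Section \ref{RegProof} and Theorem \ref{thm:est} in Section \ref{EstProof}.

\section{Preliminaries}\label{Prelim}

Replacing $u$ by $-u$ if necessary, we assume throughout that $\Theta>(n-4)\pi/2$. For a symmetric matrix $M$ we write $M[\xi]=\xi\cdot M\xi$.

\subsection{Viscosity solutions}
We use four standard facts.

\smallskip
\textbf{(V1)} The theorem on sums \cite[Theorem 3.2]{CIL}. Suppose $u_1(z')-u_2(z)-\phi(z',z)$ has a local maximum, where $u_1,u_2$ are continuous and $\phi\in C^2$. Then for each $\ep>0$ there are a limiting superjet $(D_{z'}\phi,A)$ of $u_1$ and a limiting subjet $(-D_z\phi,B)$ of $u_2$ such that
$$A[\xi']-B[\xi]\le D^2\phi[(\xi',\xi)]+\ep(|\xi'|^2+|\xi|^2).$$

\smallskip
\textbf{(V2)} Savin's theorem \cite{S}. For each quadratic solution $q$ of \eqref{eq} there is $\ep>0$ such that any viscosity solution with $|u-q|\le\ep r^2$ in $B_r$ is $C^{2,\alpha}$, hence analytic, in $B_{r/2}$, with $|D^2u-D^2q|\le1$ there. In particular, a solution is analytic near each point where it is twice differentiable, meaning that it has a second-order Taylor expansion.

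\smallskip
\textbf{(V3)} If a continuous function $u$ is touched from both sides by paraboloids at each point of a set of positive measure, then it is twice differentiable somewhere. Indeed, the paraboloids are uniform on a compact set $E$ of positive measure. Whitney's theorem gives $\tilde u\in C^{1,1}$ with $|u-\tilde u|\le C\operatorname{dist}(\cdot,E)^2$ near $E$. Take a density point of $E$ at which $\tilde u$ is twice differentiable.

\smallskip
\textbf{(V4)} If $T>(n-2)\pi/2$, then $\{F\ge T\}$ is convex \cite{Y} and its elements are uniformly bounded below. So a viscosity subsolution of $F=T$ is locally semi-convex. Its Hessian lies in $\{F\ge T\}$ almost everywhere and has nonnegative singular part. Hence its mollifications are classical subsolutions.

\subsection{Rank-one perturbations}
Since $F(M)=\arg\det(I+iM)$, we have
\begin{equation}\label{rank1}
F(M+s\,\ell\otimes\ell)-F(M)=\arg(1+is\zeta),\qquad \zeta=\ell\cdot(I+iM)^{-1}\ell,
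\end{equation}
with the argument taken in $(-\pi,\pi)$. Here $\operatorname{Re}\zeta=(I+M^2)^{-1}[\ell]$.

\begin{lem}\label{lem:two}
Let $|\nu|=1$ and $K>0$, and suppose that
$$A[\xi+\sigma\nu]-B[\xi]\le-K\sigma^2\qquad\text{for all }\xi\in\re^n,\ \sigma\in\re.$$
Then there are a symmetric matrix $S$ with $S\nu=0$ and a vector $\ell$ with $\ell\cdot\nu=1$ such that
$$A=S+A[\nu]\,\ell\otimes\ell,\qquad A[\nu]\le-K,\qquad B\ge S+\tfrac K2\,\ell\otimes\ell.$$
Moreover, for every symmetric matrix $R$,
$$F(R+B)-F(R+A)\ge2\arctan\frac{K}{2(1+|R\nu|^2)}.$$
\end{lem}

\begin{proof}
The choices $\xi=0$ and $\xi=-\sigma\nu$ give $A[\nu]\le-K$ and $B[\nu]\ge K$. Let $\ell=A\nu/A[\nu]$ and $\ell'=B\nu/B[\nu]$. Write $A=S+A[\nu]\ell\otimes\ell$ and $B=S'+B[\nu]\ell'\otimes\ell'$, so that $S\nu=S'\nu=0$. The hypothesis, applied to the vectors $\xi-(\ell\cdot\xi)\nu$ and $\xi-(\ell'\cdot\xi)\nu$, gives $S'[\xi]\ge S[\xi]+K((\ell-\ell')\cdot\xi)^2$. Adding $K(\ell'\cdot\xi)^2$ proves the lower bound for $B$.

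Now use \eqref{rank1} with $M=R+S$ and $s=\pm K/2$. We get
$$F(R+B)-F(R+A)\ge\arg\Big(1-\tfrac{K^2}4|\zeta|^2+iK\operatorname{Re}\zeta\Big)\ge2\arctan\Big(\tfrac K2\operatorname{Re}\zeta\Big).$$
Finally, $\operatorname{Re}\zeta\ge(\ell\cdot\nu)^2/(I+M^2)[\nu]=1/(1+|R\nu|^2)$.
\end{proof}

The next lemma is the algebraic form of a rotation in the first variable.

\begin{lem}[Partial rotation]\label{lem:rot}
Let $a>0$ and $\delta=(1+a^2)/2a$.

\textbf{Part 1:} For every symmetric $M$, we have $F(M+2a\,e_1\otimes e_1)\le F(M)+2\arctan a$.

\textbf{Part 2:} If $M_{11}+a+\delta>0$, define
$$M^\flat[\xi]=\min_{\sigma\in\re}\big\{(M+a\,e_1\otimes e_1)[\xi+\sigma e_1]+\delta\sigma^2\big\}-a\xi_1^2.$$
Then $F(M+2a\,e_1\otimes e_1)=F(M^\flat)+2\arctan a$.
\end{lem}

\begin{proof}
Write $m=Me_1+ae_1=(m_1,m')$, and let $M'$ be the lower right $(n-1)\times(n-1)$ block of $M$. Put $\Delta=\det(I+iM')$ and $\gamma=im_1+m'\cdot(I+iM')^{-1}m'$, so that $\operatorname{Re}\gamma\ge0$. Then
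$$\det(I+iM+is\,e_1\otimes e_1)=\Delta\,(1-ia+\gamma+is).$$
A vertical segment of length $2a$ in $\{\operatorname{Re}\ge1\}$ subtends an angle of at most $2\arctan a$ at the origin. This proves Part 1.

For Part 2, note that $M^\flat=M-m\otimes m/(m_1+\delta)$. We compute the determinant of $\left(\begin{smallmatrix}I+iM&im\\ im^T&i(m_1+\delta)\end{smallmatrix}\right)$ by eliminating first the last entry, and then the block $I+iM'$. Using $1+a^2=2a\delta$, we find
\begin{align*}
i(m_1+\delta)\det(I+iM^\flat)&=\Delta\big[(1-ia+\gamma)(i\delta+\gamma)-\gamma^2\big]\\
&=(1-ia+i\delta)\,\Delta\,(1+ia+\gamma).
\end{align*}
Thus $F(M+2a\,e_1\otimes e_1)-F(M^\flat)$ is constant on the half-space $\{m_1+\delta>0\}$. At $M=-a\,e_1\otimes e_1$ it equals $2\arctan a$.
\end{proof}

\subsection{Strict concavity at supercritical phases}

\begin{lem}\label{lem:conc}
Let $0<\vartheta<\pi/2$, $\Sigma=\{F\ge(n-2)\pi/2+\vartheta\}$ and $k=1+\cot\vartheta$. Let $\mu$ be a probability measure and let $M(y)$ be a bounded measurable function with values in $\Sigma$. Put $P=M+kI\ge I$, and denote $\mu$-averages by bars. If $R\ge0$, $\ep\ge0$, and $F(M(y))\ge F(\bar M+R)-\ep$ for all $y$, then
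$$\int P^{-1}d\mu\ \ge\ \bar P^{-1}\ \ge\ (\bar P+R)^{-1}$$
and
$$\tr\Big(\int P^{-1}d\mu-(\bar P+R)^{-1}\Big)\le C(n,\vartheta)\,\ep.$$
\end{lem}

\begin{proof}
The matrix inequalities express the convexity and monotonicity of inversion. For the trace bound, we show that
$$\Phi(M)=-e^{-\gamma F(M)}+c_0\tr(M+kI)^{-1}$$
is concave and nondecreasing on $\Sigma$, for $\gamma$ large and then $c_0$ small. The bound then follows from $\Phi(\bar M+R)\ge\int\Phi(M)\,d\mu$.

By Davis' theorem \cite{D}, it suffices to treat $\Phi$ as a function of the eigenvalues. It is nondecreasing for small $c_0$, because $1+\lambda_i^2\le C(\lambda_i+k)^2$.

Write $\lambda_i=\cot\alpha_i$, where $\alpha_i>0$ and $\sum\alpha_i\le\pi-\vartheta$. For positive angles $\beta_i$ with sum less than $\pi$,
$$\sum\cot(\beta_i)\,y_i^2\ge\cot\Big(\sum\beta_i\Big)\Big(\sum y_i\Big)^2.$$
Indeed, for two angles the difference is a quadratic form with positive diagonal and determinant $1$, and the general case follows by induction. Take $\beta_i=(1+\vartheta/2\pi)\alpha_i$. Since $\cot\alpha_i-\cot\beta_i\ge c/\alpha_i$, we obtain
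$$\sum\lambda_iy_i^2\ge c\sum y_i^2/\alpha_i-C\Big(\sum y_i\Big)^2.$$
For large $\gamma$, the second derivative of $-e^{-\gamma F}$ in the direction $((1+\lambda_i^2)y_i)_i$ is therefore
$$-\gamma e^{-\gamma F}\Big(2\sum\lambda_iy_i^2+\gamma\Big(\sum y_i\Big)^2\Big)\le-c\sum y_i^2/\alpha_i.$$
The second derivative of $\sum(\lambda_i+k)^{-1}$ in the same direction is
$$2\sum\frac{(1+\lambda_i^2)^2}{(\lambda_i+k)^3}\,y_i^2\le C\sum y_i^2/\alpha_i.$$
So $\Phi$ is concave for small $c_0$.
\end{proof}

\subsection{Lipschitz continuity}
The constant in the next lemma depends on the modulus of continuity of the solution, so there is no conflict with \cite{FLW}.

\begin{lem}\label{lem:lip}
Continuous viscosity solutions of \eqref{eq} are locally Lipschitz.
\end{lem}

\begin{proof}
Rescale so that $u$ is a solution near $\overline{B_3}$, and let $\eta=1/(10n)$. Choose $s_0<1$ such that $|u(y)-u(x)|\le\eta$ whenever $x,y\in\overline{B_3}$ and $|y-x|\le s_0$. Let $\omega(s)=Ls-s^2/2$, with $L\ge1$ so large that $\omega(s_0)\ge\eta$. For $x_0\in B_1$, consider
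$$u(y)-u(x)-\omega(|y-x|)-\eta|x-x_0|^2\qquad\text{on }\{|x-x_0|\le1,\ |y-x|\le s_0\}.$$
This function is nonpositive on the boundary and on the diagonal. At a positive maximum, (V1) gives $A,B$ with $F(A)\ge\Theta\ge F(B)$ and
$$(A-\eta I)[\xi+\sigma\nu]-(B+3\eta I)[\xi]\le-\sigma^2,\qquad \nu=\frac{y-x}{|y-x|}.$$
Lemma \ref{lem:two} then gives $2\arctan\frac12\le4n\eta$, which is false. Taking $x=x_0$, we conclude that $u(y)-u(x_0)\le L|y-x_0|$ for $|y-x_0|\le s_0$.
\end{proof}

\section{Two criteria for twice differentiability}\label{Crit}

\subsection{Touching from below}
Since $\Theta>(n-4)\pi/2$, the second smallest eigenvalue of any matrix with $F\ge\Theta$ is bounded below by a constant. We use this to turn one-sided information into two-sided information.

\begin{prop}\label{prop:below}
Let $u$ be a viscosity solution of \eqref{eq}, touched from below at $z_0$ by $\phi\in C^2$. Suppose that for each unit vector $\nu$ there is $s>0$ with $F(D^2\phi(z_0)+s\,\nu\otimes\nu)>\Theta$. Then $u$ has a point of twice differentiability.
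\end{prop}

\begin{proof}
By compactness of the sphere, there are $\eta,s_0>0$ such that the matrix $M_0=D^2\phi(z_0)-30\eta I$ satisfies
\begin{equation}\label{margin}
F(M_0+s_0\,\nu\otimes\nu)>\Theta\qquad\text{for all unit }\nu.
\end{equation}

\textbf{Step 1 (the contact set has positive measure).} Let $q$ be the quadratic polynomial with the same $1$-jet as $\phi$ at $z_0$ and with $D^2q=M_0+29\eta I$. Then $u-q\ge\eta|z-z_0|^2/4$ in a small closed ball centered at $z_0$. Let $\Gamma$ be the convex envelope of $u-q$ in this ball, and let $E=\{u-q=\Gamma\}$.

Let $u_j\to u$ be inf-convolutions of $u$, which are semi-concave supersolutions. Let $E_j$ be the set of minimum points of the functions $u_j-q-p\cdot z$, as $p$ ranges over a fixed small ball. For large $j$ these points are interior. At almost every point of $E_j$ we have $D^2u_j\ge D^2q$ and $F(D^2u_j)\le\Theta$, so $D^2u_j\le M_0+s_0I$ by \eqref{margin}. The area formula gives $|E_j|\ge c>0$, with $c$ independent of $j$. Since $\limsup E_j\subset E$, we get $|E|>0$.

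\medskip
\textbf{Step 2 (touching from above).} Take a density point of $E$ at which $\Gamma$ is twice differentiable, and move it to the origin. By (V3), it suffices to show that $u$ is touched from above by a paraboloid at every such point.

Let $T$ be the second-order Taylor polynomial of $\Gamma$ at $0$. Put $q_1=q+T-\eta|z|^2/4$ and $f=u-q_1$. Then $D^2q_1\ge M_0+28\eta I$. Near $0$ we have $f\ge0$, and $f\le\eta|z|^2/2$ on $E$.

Suppose $f$ is not $O(|z|^2)$. Then there are arbitrarily small $r$ for which $\Lambda:=r^{-2}\sup_{B_r}f$ is arbitrarily large and $\sup_{B_{r'}}f\le\Lambda r'^2$ for $r\le r'\le3r$. Rescale so that $r=1$, and choose $y_0\in\overline{B_1}$ with $f(y_0)=\Lambda$. Then $f(y)\le2\Lambda(1+|y-y_0|^2)$ in $\overline{B_3}$.

Let $K=2s_0+20\eta$ and $\omega(s)=K(s-s^2/2)$. On $\{|y-y_0|\le1,\ |y-x|\le1\}$, consider
$$\frac\eta\Lambda f(y)-f(x)-\omega(|y-x|)-4\eta|y-y_0|^2.$$
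This function is nonpositive on the boundary and on the diagonal. By density, there is a point $x$ of the rescaled set $E$ with $|x-y_0|=o(1)$ as $r\to0$. The value at $(y_0,x)$ is at least $\eta/2-o(1)$. So there is an interior maximum with $x\ne y$.

Let $\nu=(y-x)/|y-x|$. By (V1), there are $A,B$ with
$$F(D^2q_1+A)\ge\Theta\ge F(D^2q_1+B)$$
such that $A^*=(\eta/\Lambda)A+\eta I$ satisfies
$$A^*[\xi+\sigma\nu]-B[\xi]\le-K\sigma^2+10\eta|\xi+\sigma\nu|^2+\eta|\xi|^2\le-2s_0\sigma^2+21\eta|\xi|^2.$$
Lemma \ref{lem:two} gives
$$A^*=S+A^*[\nu]\,\ell\otimes\ell,\qquad B+21\eta I\ge S+s_0\,\ell\otimes\ell,\qquad |\ell|\ge1.$$

The second smallest eigenvalue of $A$ is bounded below independently of $\Lambda$. So for large $\Lambda$, the matrix $A^*$ has at most one negative eigenvalue. It follows that $S\ge0$: if $S[\xi]<0$, then $A^*$ is negative definite on the span of $\nu$ and $\xi-(\ell\cdot\xi)\nu$. Hence $D^2q_1+B\ge M_0+s_0\,\ell\otimes\ell$, which contradicts \eqref{margin}.
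\end{proof}

\subsection{A Hamilton--Jacobi inequality}
From now on we write $z=(t,x)\in\re\times\re^{n-1}$.

\begin{prop}\label{prop:HJ}
Let $u$ be a Lipschitz function on $\overline{B_1}$ with no point of twice differentiability in $B_1$, and let $a$ be sufficiently large. After a rigid motion that takes a point of $B_{1/2}$ to the origin, we have near the origin
$$u=Q+e^{-\Lambda t}w.$$
Here $\Lambda>0$, and $Q$ is a smooth function whose Hessian depends only on $t$ and has the form
$$D^2Q=\operatorname{diag}(-a+O(t),\,a,\dots,a).$$
The function $w$ is Lipschitz, $w(0)=0$, and for some $\kappa>0$,
\begin{equation}\label{HJ}
w_t+2\kappa|D_xw|^2\le0\qquad\text{a.e.}
\end{equation}
Moreover, there are points of differentiability $z_j\to0$ with $Dw(z_j)\to0$.
\end{prop}

\begin{proof}
For $y\in B_{1/4}$, let $f=u-\frac a2|z-y|^2$. Then
$$f+\frac{|Df|^2}{4a}=u-\frac a4|z-y|^2-\frac12Du\cdot(z-y)+\frac{|Du|^2}{4a}.$$
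For large $a$, the function $f(z)+|p|^2/4a$ therefore attains its maximum over the closure of the graph of $Df$ at a pair $(z_0,p_0)$ with $z_0\in B_{1/2}$.

Suppose that $p_0=0$ for every $y$. Then $|Df|^2\le4a(f(z_0)-f)$ almost everywhere, so $\sqrt{f(z_0)-f}$ is $\sqrt a$-Lipschitz. With $P_y=f(z_0)+\frac a2|z-y|^2$, this gives
$$P_y-a|z-z_0|^2\le u\le P_y\qquad\text{in }B_1.$$
If $y'$ corresponds to $z_0'$, then $P_y-P_{y'}$ is affine with gradient $a(y'-y)$, and its absolute value is at most $a\max(|z-z_0|,|z-z_0'|)^2$. Hence $|y-y'|\le6|z_0-z_0'|$. So $u$ is touched from both sides by paraboloids on a set of positive measure. By (V3), this contradicts our hypothesis.

Thus $p_0\neq0$ for some $y$. Choose coordinates in which $z_0=0$ and $p_0=be_1$ with $b>0$. Set $v=f-f(0)-bt+at^2$, so that $Df=(b-2at)e_1+Dv$. Maximality gives
$$v+bt-at^2+\frac{2b(v_t-2at)+|D_xv|^2}{4a}\le0.$$
With $\Lambda=2a/b$, this reads
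$$v_t+\Lambda v+\frac{|D_xv|^2}{2b}\le\Lambda at^2.$$
Let $v_0(t)=O(t^3)$ solve $v_0'+\Lambda v_0=\Lambda at^2$ with $v_0(0)=0$. Then $w=e^{\Lambda t}(v-v_0)$ and $Q=u-(v-v_0)$ have the stated properties, with $\kappa=1/(8b)$. The points $z_j$ exist because $(0,p_0)$ lies in the closure of the graph of $Df$.
\end{proof}

\section{Proof of Theorem \ref{thm:reg} (Partial regularity)}\label{RegProof}

By Lemma \ref{lem:lip}, (V2) and scaling, it suffices to show that a Lipschitz solution $u$ on $\overline{B_1}$ is twice differentiable somewhere. Assume that it is not.

Apply Proposition \ref{prop:HJ} with $a\ge8$ so large that, for some $\vartheta\in(0,\pi/2)$,
$$\hat\Theta:=\Theta+2\arctan a\ \ge\ (n-2)\pi/2+2\vartheta.$$
This is possible because $\Theta>(n-4)\pi/2$. Note that $\delta=(1+a^2)/2a\ge4$.

We will use a large number $N$ and a scale $\rho$ that is small depending on $N$. The constants $c,C$ depend on the data fixed so far, \emph{but not on $N$ or $\rho$}. Constants $C_N$ may also depend on $N$.

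Define
$$\cA(M,p,s,t)=D^2Q(t)+e^{-\Lambda t}\big(M-\Lambda(e_1\otimes p+p\otimes e_1)+\Lambda^2s\,e_1\otimes e_1\big),$$
so that $D^2(Q+e^{-\Lambda t}\phi)=\cA(D^2\phi,D\phi,\phi,t)$. With $G=F\circ\cA$, the function $w$ is a viscosity solution of
$$G(D^2w,Dw,w,t)=\Theta.$$
For small $|t|$, \emph{the function $G$ is uniformly Lipschitz in all its arguments}. For the variable $t$, this holds because $\partial_t\cA=\partial_tD^2Q-\Lambda(\cA-D^2Q)$ and $|\tr((I+\cA^2)^{-1}\cA)|\le n$.

Integrating \eqref{HJ} along segments gives, near the origin,
\begin{equation}\label{HJint}
w(t+\tau,x+y)\le w(t,x)+\frac{|y|^2}{8\kappa\tau}\qquad(\tau>0).
\end{equation}

\subsection{Segments along which $w$ is nearly constant}

\begin{lem}\label{lem:seg}
For small $\rho$ there is $z_*$ with $|z_*|\le2\rho^{3/4}$ and
$$w(z_*+3\rho e_1)\ge w(z_*)-12\rho^{5/2}.$$
\end{lem}

\begin{proof}
For $z$ in a fixed small closed ball and $0\le\tau\le3\rho$, maximize
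$$w(z+\tau e_1)-w(z)-\tau|z|^2+\rho^{1/2}(\rho\tau+\tau^2).$$
The maximum is positive, as one sees by taking $z=z_j$ with $j$ large and then $\tau$ small. Since $w$ is nonincreasing in $t$, every maximizer has $\tau>0$ and $|z|\le2\rho^{3/4}$. If some maximizer has $\tau=3\rho$, we are done. Suppose that none does.

Replace $w(z+\tau e_1)$ by $w(z')$, where $z'=(t',x')$ and $\tau=t'-t$, and subtract $|x'-x|^2/\ep$. For small $\ep$, the new function has an interior maximum with $|z|\le3\rho^{3/4}$ and $|z'-z|\le4\rho$. By (V1), there are a limiting superjet $(p',A)$ at $z'$ and a limiting subjet $(p,B)$ at $z$, with $p'-p=2\tau z$ and
\begin{align*}
A[\xi+\sigma e_1]-B[\xi]&\le-2\rho^{1/2}\sigma^2+4\sigma\,z\cdot\xi+2\tau|\xi|^2+\rho(|\xi+\sigma e_1|^2+|\xi|^2)\\
&\le-\rho^{1/2}\sigma^2+C\rho|\xi|^2.
\end{align*}
Since $w$ is Lipschitz, $R=\cA(0,p,w(z),t)$ is bounded. Lemma \ref{lem:two} gives
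$$G(B+C\rho I,p,w(z),t)-G(A,p,w(z),t)\ge c\rho^{1/2}.$$
The equation and the Lipschitz continuity of $G$ bound the left side by $C\rho$. This is a contradiction for small $\rho$.
\end{proof}

\subsection{A supercritical subsolution}
Let
$$g(t,x)=\max_{|\sigma|\le\rho}\big\{w(t+\sigma,x)-\sigma^2/2\big\}.$$
Then $g\ge w$, and $g$ has the same Lipschitz bound as $w$. It also satisfies \eqref{HJint}, and hence \eqref{HJ}. Since $w$ is nonincreasing in $t$, the maximum is attained only at values $|\sigma|<\rho$ on the open set
$$\cU=\{|z|<\rho^{1/2}:\ g(z)>w(z-\rho e_1)-\rho^2/2\}.$$

\begin{lem}\label{lem:sub}
In $\cU$, the function $Q+at^2+e^{-\Lambda t}g$ is a viscosity subsolution of $F=\hat\Theta-C\rho$.
\end{lem}

\begin{proof}
Let $\phi\in C^2$ touch $g$ from above at $z=(t,x)\in\cU$, and let $\sigma_0$ be a maximizer at $z$. For $(t',x',\sigma)$ near $(t,x,\sigma_0)$,
\begin{equation}\label{touch}
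w(t'+\sigma,x')\le\phi(t',x')+\sigma^2/2,
\end{equation}
with equality at $(t,x,\sigma_0)$. Keeping $t'+\sigma$ fixed, we see that $\phi_t=\sigma_0$ and $\phi_{tt}\ge-1$ at $z$. Inequality \eqref{HJint} for $g$ gives $2\kappa|D_x\phi|^2\le-\phi_t\le\rho$. Thus
$$|t|+|\phi|+|D\phi|\le C\rho^{1/2}\qquad\text{at }z.$$

Let $\ell$ be any vector. In \eqref{touch}, take $(t',x')=z+\xi+(\ell\cdot\xi)e_1$ and $\sigma=\sigma_0-\ell\cdot\xi$. This shows that $w$ is touched from above at $z+\sigma_0e_1$ by a function with gradient $D\phi$ and Hessian
$$M_\ell[\xi]=D^2\phi[\xi+(\ell\cdot\xi)e_1]+(\ell\cdot\xi)^2.$$
Therefore $G(M_\ell,D\phi,\phi,t)\ge\Theta-C\rho$.

Let $M=\cA(D^2\phi,D\phi,\phi,t)$ and $\lambda=e^{-\Lambda t}\le2$. Write
$$M+a\,e_1\otimes e_1=\lambda D^2\phi+E.$$
Then $|Ee_1|\le C\rho^{1/2}$. Since $\delta\ge4$ and $\phi_{tt}\ge-1$, we have $M_{11}+a+\delta>0$, so $M^\flat$ is defined. Choose $\ell$ so that $\sigma=\ell\cdot\xi$ attains the minimum in the definition of $M^\flat[\xi]$. Then
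\begin{align*}
M^\flat[\xi]&=\lambda M_\ell[\xi]+E[\xi]-a\xi_1^2+2\sigma\,Ee_1\cdot\xi+(\delta-\lambda+E_{11})\sigma^2\\
&\ge\cA(M_\ell,D\phi,\phi,t)[\xi]-C\rho|\xi|^2.
\end{align*}
So $F(M^\flat)\ge\Theta-C\rho$. By Part 2 of Lemma \ref{lem:rot},
$$F(M+2a\,e_1\otimes e_1)\ge\hat\Theta-C\rho.$$
The matrix on the left is the Hessian of $Q+at^2+e^{-\Lambda t}\phi$.
\end{proof}

By (V4), $D^2g\ge-CI$ locally in $\cU$. Define the smooth function $\tilde g$ by letting $e^{-\Lambda t}\tilde g$ be the mollification of $e^{-\Lambda t}g$ at scale $\rho^3$. Then $|\tilde g-g|\le C\rho^3$ and $|D\tilde g|\le C$. Jensen's inequality gives, for $|z|\le\rho^{1/2}$,
\begin{equation}\label{HJg}
\tilde g_t+\kappa|D_x\tilde g|^2\le0.
\end{equation}
Let $\cU'$ be the set of points at distance more than $\rho^3$ from the complement of $\cU$. By (V4), the matrix
$$M:=\cA(D^2\tilde g,D\tilde g,\tilde g,t)+2a\,e_1\otimes e_1$$
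satisfies
\begin{equation}\label{sub}
F(M)\ge\hat\Theta-C\rho\quad\text{and}\quad D^2\tilde g\ge-CI\qquad\text{in }\cU'.
\end{equation}

Now set
$$r=\rho^{3/4},\qquad h=\rho r,\qquad H=e^Nh.$$
Note that $H^2/\rho=C_N\rho^{5/2}$, which is much smaller than $\rho^2$.

\begin{lem}\label{lem:window}
Let $|z|\le\rho^{2/3}$ and $2\rho\le\tau\le4\rho$. Then
$$\tilde g(t+\tau,x+y)\le w(z)+C_N\rho^{5/2}\qquad\text{for }|y|\le2H.$$
Suppose in addition that $\tilde g(t+\tau,x+y_0)\ge w(z)-C_N\rho^{5/2}$ for some $|y_0|\le H$. Then the disc $\{t+\tau\}\times B_{2H}(x)$ lies in $\cU'$, and $|\tilde g-w(z)|\le C_N\rho^{5/2}$ on it.
\end{lem}

\begin{proof}
By \eqref{HJint},
$$w(t',x+y)\le w(z)+C_N\rho^{5/2}\qquad\text{for }t+\rho/2\le t'\le t+6\rho,\quad |y|\le5H.$$
This gives the first assertion. It also shows that a point $(t+\tau,x+y)$ with $|y|\le4H$ lies in $\cU'$ whenever $g>w(z)-\rho^2/4$ there.

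Let $\psi(y)=g(t+\tau,x+y_0+y)-w(z)$. Let $R\le3H$ be maximal such that $\psi>-\rho^2/4$ in $B_R$. Then $\psi$ is semi-convex in $B_R$, so
$$\psi(y)\ge2\psi(0)-\psi(-y)-CR^2\ge-C_N\rho^{5/2}\qquad\text{in }B_R.$$
Hence $R=3H$, which proves the second assertion.
\end{proof}

\subsection{Averaging over many scales}
Let $\mu$ be the probability measure on the annulus $\{h\le|y|\le H\}\subset\re^{n-1}$ given in polar coordinates $y=s\omega$ by
$$d\mu=\frac{1}{1-e^{-N}}\,\frac{h\,ds}{s^2}\,d\omega,$$
where $d\omega$ is normalized surface measure. Then $\int|y|\,d\mu\le2Nh$. The density of $\mu$ is comparable to that of the uniform measure on the annulus, up to a factor $C_N$. Put
$$\bar g(t,x)=\int\tilde g(t,x+y)\,d\mu(y).$$
For $2\rho<\tau<4\rho$, let
$$d(\tau)=\frac{(\tau-2\rho)(4\rho-\tau)}{\rho^2}\in(0,1],\qquad\varphi(\tau)=\frac{\beta}{d(\tau)^4},\qquad\beta=N^2hr=N^2\rho^{5/2}.$$
We maximize
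$$\Psi(z,\tau)=\bar g(t+\tau,x)-w(z)-\rho|z|^2-\varphi(\tau)$$
over $|z|\le\rho^{2/3}$ and $2\rho<\tau<4\rho$.

\medskip
\textbf{Step 1 (the maximum point).} Lemma \ref{lem:window} applies at $(z_*,3\rho)$ with $y_0=0$. By semi-convexity and the symmetry of $\mu$, we have $\bar g\ge\tilde g-CH^2$ at $z_*+3\rho e_1$. Therefore
\begin{equation}\label{maxval}
\max\Psi\ge-C\beta.
\end{equation}
From now on $(z,\tau)$ denotes a maximum point, and $d=d(\tau)$. By \eqref{maxval} and the first assertion of Lemma \ref{lem:window}, we have $|z|\le C_Nr$ and $d\ge1/C_N$. In particular, the maximum is interior.

By \eqref{maxval}, the second assertion of Lemma \ref{lem:window} also applies. So \eqref{sub} holds on the disc $\{t+\tau\}\times B_{2H}(x)$. We regard $\tilde g$, its derivatives, and $M$ as functions of $y$ on this disc. Derivatives of $\bar g$ are evaluated at its center, and bars denote $\mu$-averages. Let $\lambda=e^{-\Lambda(t+\tau)}$. With $k$ as in Lemma \ref{lem:conc},
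\begin{equation}\label{P}
P:=M+kI\ge I,\qquad |P-\lambda D^2\tilde g|\le C.
\end{equation}
Set
$$J=Nr/d^3,\qquad\text{so that}\qquad r\le J\le C_Nr.$$
Maximality in $\tau$ and the definition of $\varphi$ give
\begin{equation}\label{tau}
\bar g_t=\varphi',\qquad\bar g_{tt}\le\varphi'',\qquad|\varphi'|+\rho|\varphi''|\le CJ^2.
\end{equation}

For every vector $\ell$, the function
$$\zeta_\ell(z+\xi)=\bar g\big(z+\xi+(\tau+\ell\cdot\xi)e_1\big)-\rho|z+\xi|^2-\varphi(\tau+\ell\cdot\xi)-\max\Psi$$
touches $w$ from below at $z$. Its gradient there is $D\bar g-2\rho z$, and $|w(z)-\bar g|\le\rho$. By the Lipschitz continuity of $G$ and Part 1 of Lemma \ref{lem:rot}, for every symmetric matrix $S$,
\begin{equation}\label{transfer}
G(D^2\bar g+S-2\rho I,D\zeta_\ell,w(z),t)\le\Theta\quad\Longrightarrow\quad F(\bar M+\lambda S)\le\hat\Theta+C\rho.
\end{equation}

\medskip
\textbf{Step 2 (a direction of small variation).} Let
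$$m=\lambda D^2\bar g\,e_1,\qquad b=\bar Pe_1-m,\qquad\theta=\bar P^{-1}m,\qquad\xi_0=\bar P^{-1}b=e_1-\theta.$$
By \eqref{P}, $|b|\le C$. By \eqref{tau}, the number $q:=\lambda\varphi''-m_1+J^2/\rho$ is positive. For $\ell=m/q$ we have $D^2\zeta_\ell=D^2\bar g+S-2\rho I$, where
$$\lambda S=m\otimes\ell+\ell\otimes m-(\lambda\varphi''-m_1)\,\ell\otimes\ell\ \ge\ m\otimes m/q.$$
Since $w$ is a supersolution, \eqref{transfer} gives $F(\bar M+m\otimes m/q)\le\hat\Theta+C\rho$. Together with \eqref{sub}, Lemma \ref{lem:conc} yields
\begin{equation}\label{gaps}
\tr\Big(\int P^{-1}d\mu-\bar P^{-1}\Big)\le C\rho
\end{equation}
and
$$\frac{|\theta|^2}{q+\theta\cdot m}=\tr\big(\bar P^{-1}-(\bar P+m\otimes m/q)^{-1}\big)\le C\rho.$$
Now $\theta\cdot m=\theta\cdot(\bar Pe_1-b)=m_1-\theta\cdot b$. So by \eqref{tau},
$$|\theta|^2\le C\rho\big(\lambda\varphi''+J^2/\rho-\theta\cdot b\big)\le CJ^2+C\rho|\theta|.$$
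Therefore
\begin{equation}\label{tilt}
|\theta|\le CJ\le C_Nr.
\end{equation}

We claim that $\chi:=-\xi_0\cdot D\tilde g$ is almost constant on the annulus. Expanding the square and using \eqref{gaps}, we find
$$\int P^{-1}[P\xi_0-b]\,d\mu=\Big(\int P^{-1}d\mu-\bar P^{-1}\Big)[b]\le C\rho.$$
By Lemma \ref{lem:window}, $\tilde g$ has oscillation at most $C_N\rho^{5/2}$ on $B_{2H}$. We integrate the nonnegative function $\sum_{i\ge2}P_{ii}=\lambda\Delta_x\tilde g+O(1)$ against a cutoff function, and obtain
$$\int\sum_{i\ge2}P_{ii}\,d\mu\le C_N\,\frac{\rho^{5/2}}{h^2}=\frac{C_N}\rho.$$
Every vector $v$ satisfies $v_i^2\le P_{ii}\,P^{-1}[v]$. Also, by \eqref{P},
$$|D_x\chi|\le C\sum_{i\ge2}|(P\xi_0-b)_i|+C.$$
Cauchy--Schwarz now gives $\int|D_x\chi|\,d\mu\le C_N$. The annulus is connected since $n\ge3$, so by the Poincar\'e inequality,
\begin{equation}\label{chi}
\int|\chi-\bar\chi|\,d\mu\le C_Nh=C_N\rho^{1/4}r^2.
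\end{equation}

\medskip
\textbf{Step 3 (upper bound for the slope).} Write $\theta=(\theta_1,\theta')$, so that
$$\chi=-(1-\theta_1)\tilde g_t+\theta'\cdot D_x\tilde g.$$
By \eqref{HJg} and \eqref{tilt}, we have $|D_x\tilde g|^2\le C\chi+CJ^2$. Averaging \eqref{HJg} and using \eqref{tau}, we get $\kappa|D_x\bar g|^2\le-\bar g_t\le CJ^2$. Hence $\bar\chi\le CJ^2$, and so
$$|D_x\tilde g|\le CJ+C|\chi-\bar\chi|^{1/2}.$$
Let $\mu'$ be any measure with total mass at most $C$ and with $\mu'\le C_N\mu$. Then \eqref{chi} gives
\begin{equation}\label{slope}
\int|D_x\tilde g|\,d\mu'\le CJ+C_N\rho^{1/8}r\le CJ,
\end{equation}
since $\rho$ is small depending on $N$.

By semi-convexity, $\tilde g(y)-\tilde g(0)\le y\cdot D_x\tilde g(y)+CH^2$. Since $w$ is nonincreasing in $t$, we also have $\tilde g(0)\le w(z)+C\rho^3$. Apply \eqref{slope} with $\mu'=|y|\mu/(Nh)$. Together with \eqref{maxval}, this gives
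$$\frac\beta{d^4}\le\bar g-w(z)+C\beta\le CNhJ+C\beta=C\beta\Big(\frac1{d^3}+1\Big).$$
Thus $d\ge c$, with $c$ independent of $N$. That is,
\begin{equation}\label{upper}
J\le CNr.
\end{equation}

\medskip
\textbf{Step 4 (lower bound for the slope).} The smooth function $Q+e^{-\Lambda t}\zeta_0$ touches $u$ from below at $z$, and $u$ is nowhere twice differentiable. By Proposition \ref{prop:below}, there is a unit vector $\nu$ such that
$$G(D^2\zeta_0+s\,\nu\otimes\nu,D\zeta_0,w(z),t)\le\Theta\qquad\text{for all }s>0.$$
By \eqref{transfer}, $F(\bar M+s\,\nu\otimes\nu)\le\hat\Theta+C\rho$ for all $s>0$. Apply Lemma \ref{lem:conc} with $R=s\,\nu\otimes\nu$ and let $s\to\infty$. Since $(\bar P+R)^{-1}[\nu]\le1/s$, we obtain
\begin{equation}\label{thin}
\bar P^{-1}[\nu]\le\int P^{-1}[\nu]\,d\mu\le C\rho.
\end{equation}
In particular, $(\nu\cdot\xi_0)^2\le\bar P^{-1}[\nu]\,\bar P^{-1}[b]\le C\rho$. By \eqref{tilt}, $\xi_0$ is close to $e_1$, so $\nu$ is almost orthogonal to $e_1$. Viewing $\omega$ as a vector in $e_1^\perp$, we therefore have $\int|\nu\cdot\omega|\,d\omega\ge c$.

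At the point $y=s\omega$, we have $|\nu\cdot\omega|^2\le P^{-1}[\nu]\,P[\omega]$. So for $N\ge3$, Cauchy--Schwarz gives
\begin{align*}
cN^2&\le\Big(\int\!\!\int_{2h}^{H/2}|\nu\cdot\omega|\,\frac{ds}s\,d\omega\Big)^2\\
&\le\Big(\int\!\!\int_{2h}^{H/2}P^{-1}[\nu]\,\frac{ds}{s^2}\,d\omega\Big)\Big(\int\!\!\int_{2h}^{H/2}P[\omega]\,ds\,d\omega\Big).
\end{align*}
By \eqref{thin}, the first factor is at most $C\rho/h=C/r$.

For the second factor, let $\eta(s)\in[0,1]$ be a cutoff supported in $[h,H]$ and equal to $1$ on $[2h,H/2]$, with $|\eta'|\le C/s$. By \eqref{P},
$$0\le P[\omega]\le\lambda\,\partial_s^2\big(\tilde g(s\omega)\big)+C.$$
Multiply by $\eta$ and integrate by parts in $s$. The measure $\mu'=|\eta'|\,ds\,d\omega$ has mass at most $C$ and satisfies $\mu'\le C_N\mu$. So by \eqref{slope}, the second factor is at most $CJ+CH\le CJ$. We conclude that
\begin{equation}\label{lower}
J\ge cN^2r.
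\end{equation}

\medskip
\textbf{Step 5 (conclusion).} Inequalities \eqref{upper} and \eqref{lower} give $N\le C$, where $C$ does not depend on $N$. Choosing first $N$ large and then $\rho$ small, we reach a contradiction. So $u$ has a point of twice differentiability in every ball, and Theorem \ref{thm:reg} follows from (V2). \qed

\section{Proof of Theorem \ref{thm:est} (Uniform estimate)}\label{EstProof}

Suppose the first assertion fails. Then there are solutions $u_j$ in $B_1$, with $u_j(0)=0$ and $|Du_j|\le L$, such that $u_j$ is not analytic with $|D^2u_j|\le j$ in any ball of radius $1/j$. A subsequence converges uniformly to a viscosity solution $u$.

By Theorem \ref{thm:reg}, $u$ is analytic near some point $z$. Let $q$ be its second-order Taylor polynomial there, and let $\ep$ be the constant in (V2) for $q$. For some small fixed $r$, we have $|u-q|\le\ep r^2/2$ in $B_r(z)$. Hence $|u_j-q|\le\ep r^2$ in $B_r(z)$ for large $j$. By (V2), $u_j$ is analytic in $B_{r/2}(z)$ with $|D^2u_j|\le|D^2q|+1$. This is a contradiction.

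For the second assertion, suppose \eqref{osc} fails at $z$. Then there are $L>0$, radii $r_j\to0$ and vectors $p_j$ such that the solutions
$$r_j^{-2}\big(u(z+r_j\xi)-r_j\,p_j\cdot\xi\big)$$
have gradients bounded by $L$ in $B_1$. By the first assertion, each ball $B_{r_j}(z)$ contains a ball of radius $r_0r_j$ consisting of regular points. So $z$ is not a density point of the singular set. The Lebesgue density theorem completes the proof. \qed

\end{document}
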